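# Sum-of-Squares Lower Bounds for Paley Graphs and Low-Rate Codes

Claude

*Autonomous unpublished manuscript*

## Abstract

The limits of the Sum-of-Squares (SoS) hierarchy are well understood for cliques in random graphs, and much less so for a graph fixed in advance. We prove an SoS lower bound for every graph in which small sets of vertices have nearly independent neighborhoods, and we apply it to two classical problems. Fix $\eta>0$. On the Paley graph with $p$ vertices, SoS of degree $\Omega(\log p)$ fails to refute a clique of size $p^{1/10-\eta}$, although the clique number is conjectured to be polylogarithmic. For binary codes of length $n$ and relative distance $\frac12-\varepsilon$, with $\varepsilon$ small, SoS of degree $\Omega(n)$ fails to refute rate $(\frac15-\eta)\varepsilon^2\log\frac1\varepsilon$. So these degrees improve the McEliece–Rodemich–Rumsey–Welch bound at low rate by at most a constant factor.

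Neither problem comes with a planted distribution. Our solution is defined by the connected truncation of Jones, Potechin, Rajendran, Tulsiani and Xu. Its positivity rests on a new deterministic norm bound for graph matrices, which needs cancellation only in sums over a single vertex.

## 1 Introduction

The SoS hierarchy gives a non-increasing sequence of upper bounds $\mathrm{SoS}_2(G),\mathrm{SoS}_4(G),\dots$ on the clique number of a graph. On a random $N$-vertex graph, Barak et al. [BHKKMP16] showed that degree $o(\log N)$ certifies nothing better than $N^{1/2-o(1)}$. Many extremal problems, however, ask for the clique number of one particular graph. There an SoS lower bound rules out a whole family of proofs. The arguments for random graphs do not apply as they stand, because they take both the solution and the estimates from the input distribution.

We study two such problems. The first concerns the Paley graph $G_p$, for a prime $p\equiv1\pmod4$. It joins two elements of $\mathbb F_p$ when their difference is a nonzero square. Its clique number is conjectured to be polylogarithmic in $p$.

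**Fact 1.1 ([Lov79, KY23]).** $\mathrm{SoS}_2(G_p)=\sqrt p$ and $\mathrm{SoS}_4(G_p)=\Omega(p^{1/3})$.

This leaves open whether a large constant degree could prove the bound $p^{0.01}$.

The second problem concerns the graph $H_{n,\varepsilon}$ on $\{\pm1\}^n$ that joins words at Hamming distance at least $(\frac12-\varepsilon)n$. Its cliques are binary codes. Logarithms are in base 2.

**Fact 1.2 ([Gil52, MRRW77, Sch79]).** As $\varepsilon\to0$, the best asymptotic rate of these codes lies between $\Omega(\varepsilon^2)$ and $(2+o(1))\varepsilon^2\log\frac1\varepsilon$. The upper bound is certified by Delsarte's linear program, and hence by degree-4 SoS.

Whether the factor $\log\frac1\varepsilon$ is necessary is a long-standing question, and one might hope that higher degrees remove it. We show that neither hope is realized.

### 1.1 Our main results

**Definition 1.3 (Pseudoexpectation).** Let $D$ be even. A degree-$D$ pseudoexpectation is a linear functional $\widetilde{\mathbb E}$ on polynomials of degree at most $D$ with $\widetilde{\mathbb E}[1]=1$ that is nonnegative on squares. It satisfies $g=0$ if it vanishes on all multiples of $g$ in its domain.

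The value $\mathrm{SoS}_D(G)$ is the maximum of $\widetilde{\mathbb E}[\sum_vx_v]$ subject to $x_v^2=x_v$ for all $v$, and $x_ux_v=0$ for all distinct non-adjacent $u,v$.

**Theorem 1.4 (Paley graphs).** For every $\eta>0$ there is $c>0$ such that, for all large primes $p\equiv1\pmod4$ and all $D\le c\log p$,
$$\mathrm{SoS}_D(G_p)\ge p^{1/10-\eta}.$$

**Theorem 1.5 (Codes).** For every $\eta>0$ there are $c,\varepsilon_0>0$ such that, for $0<\varepsilon<\varepsilon_0$, all large $n$, and all $D\le c\,\varepsilon^2\log(1/\varepsilon)\,n$,
$$\frac1n\log\mathrm{SoS}_D(H_{n,\varepsilon})\ge\Big(\frac15-\eta\Big)\varepsilon^2\log\frac1\varepsilon .$$

**Remark 1.6.** With Fact 1.2, this determines the order of the SoS rate bound. It is $\Theta(\varepsilon^2\log\frac1\varepsilon)$ at every degree from 4 up to a constant multiple of $n$.

Both results follow from one theorem. For a graph on a vertex set $X$ of size $N$, put $\chi_{xy}=1$ on edges, $\chi_{xy}=-1$ on non-edges, and $\chi_{xx}=0$.

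**Definition 1.7.** The graph is *$\gamma$-unbiased* if every $Y\subseteq X$ with $1\le|Y|\le\log(1/\gamma)$ satisfies
$$\Big|\sum_{x\in X}\prod_{y\in Y}\chi_{xy}\Big|\le\gamma N .$$

**Theorem 1.8.** For every $\eta\in(0,\frac15)$ there are $c,\gamma_0>0$ with the following property. If $G$ is $\gamma$-unbiased and $N^{-1/2}\le\gamma\le\gamma_0$, then $\mathrm{SoS}_D(G)\ge\gamma^{-1/5+\eta}$ for all $D\le c\log(1/\gamma)$.

**Remark 1.9.** The degree in Theorem 1.8 is optimal up to the constant $c$, since $G(N,\frac12)$ is $\widetilde O(N^{-1/2})$-unbiased and degree $O(\log N)$ computes its clique number. We do not claim that the exponents are optimal. In particular, Theorem 1.4 does not decide whether SoS can beat the exponent $\frac12$, and at degree 4 it is weaker than Fact 1.1.

### 1.2 Our approach

Pseudocalibration [BHKKMP16] reads an SoS solution off a planted distribution that is hard to tell from the input distribution. Jones et al. [JPRTX21] faced a problem whose natural planted distribution fails this test. They kept its formula, deleted the terms not connected to the indexing vertices, and verified positivity with norm bounds suited to their input. We carry this *connected truncation* over to a setting with no distribution at all.

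The main new ingredient is the norm bound. The bounds for random graphs are false here, but we show that every vertex of a shape, up to a controlled defect, still saves a fixed power of $\gamma$. The power does not depend on the shape. This is why our exponents do not decay with the degree.

### 1.3 Related work

The closest work on Paley graphs is by Kunisky and Yu [KY23], who derandomized the degree-4 bound of Deshpande and Montanari [DM15]. They use the pseudomoments of Feige and Krauthgamer [FK03] and show that $p^{1/3}$ is the limit of those moments. They also exhibit a graph matrix whose norm on $G_p$ exceeds its norm on a random graph, which blocks a direct transfer of pseudocalibration. We know of no earlier bound for $G_p$ whose exponent is independent of the degree.

For codes, Samorodnitsky [Sam01] and Navon and Samorodnitsky [NS05] proved that Delsarte's program cannot remove the logarithm. The MRRW bound was recently improved [OAI26, GJL26]; see [Sal26] for the exponent of the linear program itself. Schrijver [Sch05] and Laurent [Lau07] introduced semidefinite strengthenings, whose asymptotic analysis is described as open in [CJJLL25]. Theorem 1.5 extends the linear programming barrier, up to a constant factor, to linearly many levels of SoS.

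The left–middle–right factorization, the recursion for intersection terms, and the idea of an intersection tradeoff lemma come from [BHKKMP16], as developed in [PR20, JPRTX21]. We prove the versions we need. Norm bounds for random graphs are in [AMP20]. Our Cauchy–Schwarz step is of the kind used for quasirandom graphs [CGW89].

### 1.4 Organization of the paper

Section 2 sets up notation and Section 3 outlines the proof. Section 4 defines the pseudoexpectation. Section 5 proves the norm bound and factors ribbons, and Section 6 proves Theorem 1.8. Section 7 derives Theorems 1.4 and 1.5, using a kernel constructed in Appendix A.

## 2 Technical Preliminaries

### 2.1 The Sum-of-Squares hierarchy

Write $D=2r$ and $x_S=\prod_{v\in S}x_v$. We specify $\widetilde{\mathbb E}$ on multilinear monomials and extend it using $x_v^2=x_v$. It is nonnegative on squares exactly when the moment matrix $(\widetilde{\mathbb E}[x_{I\cup J}])_{|I|,|J|\le r}$ is positive semidefinite (PSD). A solution for a subgraph extends by zero to the whole graph, so $\mathrm{SoS}_D$ is monotone under taking subgraphs.

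### 2.2 Ribbons and shapes

**Definition 2.1 (Ribbon).** A ribbon $R=(V_R,E_R,A_R,B_R)$ is a simple graph on a set $V_R\subseteq X$, with two subsets $A_R,B_R\subseteq V_R$ of size at most $r$. Its edges need not be edges of $G$. The matrix $M_R$ is indexed by subsets of $X$ of size at most $r$. Its only nonzero entry is $\chi_{E_R}=\prod_{uv\in E_R}\chi_{uv}$, in position $(A_R,B_R)$.

The transpose $R^{\mathsf T}$ swaps $A_R$ and $B_R$, and we write $R^\circ=V_R\setminus B_R$. A ribbon is *anchored* if each of its components meets $A_R\cup B_R$. A *shape* is the same data on an abstract vertex set.

**Definition 2.2 (Size and defect).** Let $\nu(R)$ be the maximum number of vertex-disjoint paths from $A_R$ to $B_R$, where a vertex of $A_R\cap B_R$ counts as a path. Let $\mathrm{iso}(R)$ count the vertices of degree zero outside $A_R\cup B_R$. Put
$$s(R)=|V_R|-\frac{|A_R|+|B_R|}2,\qquad \mathrm{def}(R)=\frac{|A_R|+|B_R|}2-\nu(R)+\mathrm{iso}(R).$$

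**Definition 2.3 (Composition).** If $B_R=A_{R'}$, then $R\circ R'=(V_R\cup V_{R'},\,E_R\triangle E_{R'},\,A_R,\,B_{R'})$. Thus $M_{R\circ R'}=M_RM_{R'}$. The composition is *proper* if $V_R\cap V_{R'}=B_R$, and then $s$ is additive. A composition $L\circ T\circ L'^{\mathsf T}$ is proper if $L^\circ$, $V_T$ and $L'^\circ$ are pairwise disjoint.

### 2.3 Parameters

Through Section 6, $G$ is as in Theorem 1.8, and
$$\ell=\log\tfrac1\gamma,\quad \beta=(\ell\gamma)^{1/5},\quad k=\beta^{\eta-1},\quad \rho=\frac kN,\quad \zeta=\beta^{\eta/2},\quad D_V=\Big\lceil\frac{10r}\eta\Big\rceil .$$
Let $C_0\ge1$ be the absolute constant of Lemma 6.6. We choose $c$ and $\gamma_0$ so small that $k/2\ge\gamma^{-1/5+\eta}$ and
$$3D_V\le\ell/2,\qquad 2^{C_0D_V}k\beta\le\zeta\le\tfrac1{64},\qquad 2^r\le\beta^{-1},\qquad \ell^5\le\beta^{-1}. \tag{1}$$
Note that $1/N\le\gamma^2\le\beta^{10}$ and $\ell/N\le\gamma$. Put $\lambda_R=\rho^{s(R)}$.

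## 3 An overview of the proof techniques

**Weaker norm bounds.** On $G_p$, the sum of $\chi_E$ over labeled 4-cycles is $-p(p-1)(p-3)$, whereas on a random graph it is typically $O(p^2)$. So we cannot hope to save $\sqrt\gamma$ twice per vertex, as one does for random graphs. We use two weaker savings. An independent set of inner vertices can be summed one vertex at a time, which saves about $\gamma$ per vertex. A matching across a cut saves about $\sqrt\gamma$ per edge, by Cauchy–Schwarz. The vertices missed by a maximal matching are independent, so one of the two savings is always large.

**Approximate PSD decomposition.** We write the moment matrix as $\mathcal LQ\mathcal L^{\mathsf T}$ plus a truncation error, and show that $Q$ is close to its diagonal. Repeated vertices in the product can cancel edges and so destroy the savings above. Each repetition, however, costs a factor $\rho$, and this pays for the loss.

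**Codes.** The graph $H_{n,\varepsilon}$ is far from unbiased. We sample some of its vertices and keep each edge with a probability depending on the distance between its ends. The probabilities are chosen to remove all Fourier coefficients of degree below about $\varepsilon^2n$. The resulting subgraph has bias about $\varepsilon^{\varepsilon^2n}$.

## 4 Pseudocalibration with connected truncation

**Definition 4.1.** For $|S|\le D$, let
$$\widetilde{\mathbb E}[x_S]=\sum_{(V,E)}\rho^{|V|}\chi_E .$$
The sum runs over all simple graphs $(V,E)$ with $S\subseteq V\subseteq X$ and $|V|\le D_V$ in which every component meets $S$.

**Lemma 4.2.** $\widetilde{\mathbb E}[1]=1$, and $\widetilde{\mathbb E}[x_S]=0$ unless $S$ is a clique.

*Proof.* For $S=\emptyset$ only the empty graph contributes. If $S$ contains a non-edge $e$ of $G$, then toggling $e$ pairs off the terms with opposite signs. ∎

**Lemma 4.3.** $\widetilde{\mathbb E}[\sum_vx_v]\ge k/2$.

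*Proof.* The one-vertex graph contributes $\rho$ to $\widetilde{\mathbb E}[x_v]$. For $1\le m<D_V$, there are at most $2^{mD_V}$ connected shapes on $v$ and $m$ further vertices. With $A=B=\{v\}$, each has size $m$ and defect 0. By Lemma 5.1 below, each contributes at most $\rho(k\beta)^m$ in absolute value. So $\widetilde{\mathbb E}[x_v]\ge\rho(1-\sum_{m\ge1}\zeta^m)\ge\rho/2$. ∎

It remains to show that the rescaled moment matrix
$$\Lambda[I,J]=\rho^{-(|I|+|J|)/2}\,\widetilde{\mathbb E}[x_{I\cup J}]$$
is PSD. It equals the sum of $\lambda_RM_R$ over the anchored ribbons with $|V_R|\le D_V$.

## 5 Norm bounds and factoring

### 5.1 Norm bounds

**Lemma 5.1.** Let $\alpha=(V,E,A,B)$ be a shape with $|V|\le\ell/2$. Fix distinct positions in $X$ for a set $C\subseteq A\cap B$. Then for all real functions $f$ on $X^{A\setminus C}$ and $g$ on $X^{B\setminus C}$,
$$\Big|\sum_xf(x_{A\setminus C})\,g(x_{B\setminus C})\,\chi_E(x)\Big|\le N^{s(\alpha)}\beta^{s(\alpha)-\mathrm{def}(\alpha)}\,\|f\|\,\|g\| .$$
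Here $x$ ranges over the injections $V\to X$ extending the fixed positions, and $\|\cdot\|$ is the Euclidean norm.

*Proof.* By fixing the other vertices of $A\cap B$ and applying Cauchy–Schwarz, we may assume $C=A\cap B$. Put $A'=A\setminus C$, $B'=B\setminus C$ and $W=V\setminus(A\cup B)$. Scale $f$ and $g$ to have mean square 1, and let $\mathcal I$ be the sum divided by $N^{|V\setminus C|}$. We must show that $|\mathcal I|\le\beta^{s-\mathrm{def}}$, where
$$s-\mathrm{def}=|W|-\mathrm{iso}+\nu-|C| .$$
For $\emptyset\ne Y\subseteq Y'\subseteq X$ with $|Y'|\le\ell$, and $z$ uniform in $X$, unbiasedness gives
$$\Big|\mathbb E_z\,\mathbf 1[z\notin Y']\prod_{y\in Y}\chi_{zy}\Big|\le\gamma+\ell/N\le2\gamma. \tag{2}$$

*A matching and an independent set.* Take $\nu-|C|$ disjoint paths from $A'$ to $B'$ whose inner vertices lie in $W$. From each path take the first, third, fifth, … edges. These cover its first vertex and all its inner vertices. Greedily add edges between uncovered vertices of $W$, to obtain a matching of size $\mu$. The uncovered non-isolated vertices of $W$ form an independent set $W_0$, of size $a$. By construction,
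$$2\mu+a\ge s-\mathrm{def}.$$

*The matching bound.* No matching edge lies inside $A'$ or inside $B'$. So we can partition $V\setminus C$ into $P\supseteq A'$ and $P'\supseteq B'$ such that every matching edge crosses. Absorb into $f$ and $g$ the edges and injectivity constraints that do not cross. This does not increase their mean squares. What remains is the kernel on $X^P\times X^{P'}$ given by
$$K(x,y)=\mathbf 1[y\text{ injective}]\prod_{u\in P}\kappa_u(x_u,y),\qquad \kappa_u(z,y)=\mathbf 1[z\notin y]\prod_{v\in P':\,uv\in E}\chi_{zy_v}.$$
With uniform measures, $(K^*K)(y,y')=\prod_{u\in P}\mathbb E_z[\kappa_u(z,y)\kappa_u(z,y')]$ for injective $y,y'$. Every factor has absolute value at most 1.

Suppose that $u$ is matched to $v$ and that $y'_v$ is not an entry of $y$. Then $\chi_{zy'_v}$ occurs exactly once in the factor for $u$, so by (2) this factor has absolute value at most $2\gamma$. Therefore
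$$\mathbb E_{y'}|(K^*K)(y,y')|\le(2\gamma+\ell/N)^\mu\le(\ell\gamma)^\mu .$$
The norm of a symmetric kernel is at most its largest absolute row mean. Hence $|\mathcal I|\le(\ell\gamma)^{\mu/2}$.

*The independent set bound.* Fix the positions of all vertices outside $W_0$. The remaining sum is $\sum\prod_{w\in W_0}\phi_w(x_w)$ over distinct $x_w$, where $|\phi_w|\le1$ and, by (2), $|\mathbb E\phi_w|\le2\gamma$.

Remove the distinctness condition by Möbius inversion over partitions of $W_0$. The absolute values of the coefficients sum to $a!$. After normalization, a singleton block contributes at most $2\gamma$, and a block of size $b\ge2$ at most $N^{1-b}\le\gamma^b$. Since $\mathbb E|fg|\le1$, we get $|\mathcal I|\le a!(2\gamma)^a\le(\ell\gamma)^a$.

Finally, $\max(\mu/2,a)\ge(2\mu+a)/5$, which proves the lemma. ∎

### 5.2 Factoring ribbons

Consider a graph with a distinguished vertex set $A$; for a ribbon $R$ this is $A_R$. For a vertex set $U$ with neighborhood $\mathcal N(U)$, put
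$$\partial U=(A\cup\mathcal N(U))\setminus U,\qquad \varphi(U)=|\partial U|=|A\cup U\cup\mathcal N(U)|-|U| .$$
The function $\varphi$ is submodular. By Menger's theorem, the maximum number of disjoint paths from $A$ to a set $Y$ is the minimum of $\varphi(U)$ over $U$ disjoint from $Y$.

**Definition 5.2.** A ribbon $L$ is a *left ribbon* if every edge meets $L^\circ$, $\partial L^\circ=B_L$, and $\varphi(U)>|B_L|$ for all $U\subsetneq L^\circ$. It is *trivial* if $L^\circ=\emptyset$. A ribbon $T$ is a *middle ribbon* if it is anchored and $\nu(T)=|A_T|=|B_T|$.

A left ribbon has $|B_L|$ disjoint paths from $A_L$ to $B_L$. If it is nontrivial, taking $U=\emptyset$ shows that $|A_L|>|B_L|$. Each of its vertices is connected to $A_L$, since removing from $L^\circ$ a component that misses $A_L$ would not increase $\varphi$. So $\mathrm{def}(L)=(|A_L|-|B_L|)/2$. A middle ribbon has defect 0.

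**Lemma 5.3.**

(a) Let $H$ be a graph and $A,Y\subseteq V(H)$, with $|A|\le r$. There is exactly one way to write $H$ as the union of a left ribbon $L$ with $A_L=A$ and a graph $H'$ such that $V_L\cap V(H')=B_L$, $Y\subseteq V(H')$, and $H'$ has $|B_L|$ disjoint paths from $B_L$ to $Y$.

(b) Let $L=L_1\circ F$ be a proper composition with $L_1$ a left ribbon. Then $L$ is a left ribbon if and only if $F$ is.

*Proof.* (a) Such a decomposition is determined by $U_0=L^\circ$, a set disjoint from $Y$. Indeed $B_L=\partial U_0$, the edges of $L$ are those meeting $U_0$, and $H'=H-U_0$.

The ribbon $L$ is left exactly when $\varphi(U)>\varphi(U_0)$ for all $U\subsetneq U_0$. For $U\subseteq V(H')$, the set $\partial(U_0\cup U)$ equals $\partial U$ computed in $H'$ with distinguished set $B_L$. So the paths exist exactly when $\varphi(U)\ge\varphi(U_0)$ for all $U\supseteq U_0$ disjoint from $Y$. In view of
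$$\varphi(U)\ge\varphi(U\cap U_0)+\varphi(U\cup U_0)-\varphi(U_0), \tag{3}$$
the two conditions together say that $U_0$ minimizes $\varphi$ and is contained in every minimizer. Minimizers are closed under intersection, so there is exactly one such set.

(b) The conditions on edges are equivalent. For $U\subseteq F^\circ$, the set $\partial(L_1^\circ\cup U)$ in $L$ equals $\partial U$ in $F$. So $F$ is left if $L$ is. Conversely, suppose that $F$ is left. Then (3) with $U_0=L_1^\circ$ gives $\varphi(U)\ge|B_L|$ for all $U\subseteq L^\circ$, with equality only when $U=L^\circ$. ∎

**Proposition 5.4.** The anchored ribbons are exactly the proper compositions $L\circ T\circ L'^{\mathsf T}$ with $L,L'$ left and $T$ middle. The decomposition is unique.

*Proof.* Lemma 5.3(a) with $Y=B_R$ writes any ribbon uniquely as $L\circ R'$ with $\nu(R')=|A_{R'}|$. Applied to $R'^{\mathsf T}$, it writes $R'$ uniquely as $T\circ L'^{\mathsf T}$ with $\nu(T)=|B_T|$.

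For any such proper composition $\nu(R')=\nu(T)$, because paths across $R'$ must meet $B_T$, and paths across $T$ extend through $L'$. Every vertex of $L$ is connected to $A_R$, and every vertex of $L'$ to $B_R$. So $R$ is anchored exactly when $T$ is. ∎

## 6 PSD-ness

### 6.1 Decomposition in terms of ribbons

Let $\mathcal L=\sum_L\lambda_LM_L$, summed over all left ribbons. Given a ribbon $T$ and left ribbons $F,F'$ with $B_F=A_T$ and $B_{F'}=B_T$, put
$$Z=F^\circ\cap(V_T\cup F'^\circ),\qquad Z'=F'^\circ\cap(V_T\cup F^\circ).$$

**Definition 6.1.** The pair $(F,F')$ is *attached* to $T$ if $F$ has $|A_F|$ disjoint paths from $A_F$ to $B_F\cup Z$, and $F'$ has $|A_{F'}|$ disjoint paths from $A_{F'}$ to $B_{F'}\cup Z'$.

A *tower* of height $j\ge0$ is a sequence $(F_j,\dots,F_1,T,F_1'^{\mathsf T},\dots,F_j'^{\mathsf T})$. Here $T$ is a middle ribbon, and each $(F_i,F_i')$ is attached to the composition of the ribbons between them and is not the trivial pair. The *total size* $\sigma$ of a tower is the sum of the sizes of its members.

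Each nontrivial pair increases $|A|+|B|$, so $j\le2r$. Let
$$Q=\sum_{\text{towers}}(-1)^j\rho^{\sigma}M_R,$$
where $R$ is the composition of the tower.

**Lemma 6.2.** As polynomials in $\sqrt\rho$, we have $\sum_{R\text{ anchored}}\lambda_RM_R=\mathcal LQ\mathcal L^{\mathsf T}$.

*Proof.* For a ribbon $T$, let $\Phi(T)$ be the sum of $\lambda_L\lambda_{L'}M_LM_TM_{L'}^{\mathsf T}$ over the left ribbons $L,L'$ for which $L\circ T\circ L'^{\mathsf T}$ is proper. By Proposition 5.4, the left side of the lemma is $\sum_{T\text{ middle}}\lambda_T\Phi(T)$. We claim that every ribbon $T$ satisfies
$$\mathcal LM_T\mathcal L^{\mathsf T}=\sum_{(F,F')\text{ attached to }T}\lambda_F\lambda_{F'}\,\Phi(F\circ T\circ F'^{\mathsf T}). \tag{4}$$

Take a term $(L,L')$ on the left, and form $Z,Z'$ from $L,L'$. Lemma 5.3(a) with $Y=B_L\cup Z$ writes $L=L_1\circ F$, and $F$ is left by part (b). Likewise $L'=L_1'\circ F'$.

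The set $L_1^\circ$ avoids $Z$, so it avoids $V_T\cup L'^\circ$. The same holds on the other side. Hence $(L_1,L_1')$ is a term of $\Phi(F\circ T\circ F'^{\mathsf T})$. The pair $(F,F')$ has the same sets $Z,Z'$ as $(L,L')$, so it is attached to $T$.

Conversely, a term on the right gives ribbons $L_1\circ F$ and $L_1'\circ F'$. They are left by part (b), and they have the same sets $Z,Z'$ as $(F,F')$. The uniqueness in part (a) shows that the two maps are inverse. This proves (4).

The trivial pair contributes $\Phi(T)$ to (4). Solve for this term and iterate. The recursion ends after at most $2r$ steps and produces the sum over towers. ∎

### 6.2 Statement of main lemmas

For half-integers $a,b\ge0$, let $\mathcal L_a$ be the part of $\mathcal L$ of size $a$, and $Q_b$ the part of $Q$ of total size $b$. Then $\mathcal L_0$ is the identity. The matrix $Q_0$ is diagonal, with entries
$$\mathrm{cl}(I)=\prod_{\{u,v\}\subseteq I}(1+\chi_{uv})=2^{\binom{|I|}2}\,\mathbf 1[I\text{ is a clique}].$$
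Let $\Gamma$ and $\Delta$ be the diagonal matrices with entries $2^{\binom{|I|}2}$ and $\beta^{|I|/2}$. Let $\mathcal K$ be the space of vectors supported on cliques.

**Lemma 6.3 (Middle and intersection terms).** For $0<b\le D_V$, we have $\|\Gamma^{-1/2}Q_b\Gamma^{-1/2}\|\le\zeta^b$.

**Lemma 6.4 (Left ribbons).** For $0<a\le D_V$, we have $\|\Delta\mathcal L_a\Delta^{-1}\|\le\zeta^a$ and $\mathcal L_a\mathcal K\subseteq\mathcal K$.

*Proof of Theorem 1.8, assuming these lemmas.* Let $\mathcal L_*=\sum_{a\le D_V}\mathcal L_a$ and $Q_*=\sum_{b\le D_V}Q_b$. The powers $\zeta^{1/2},\zeta,\zeta^{3/2},\dots$ sum to at most $\frac17$. So $\mathcal L_*$ is invertible, and
$$\|\mathcal L_*^{-1}\|\le2\beta^{-r/2},\qquad \|\mathcal L_a\|\le\beta^{-r/2}\zeta^a,\qquad \|Q_b\|\le2^{r^2}\zeta^b .$$
Since $Q_0$ agrees with $\Gamma$ on $\mathcal K$, we also have $v^{\mathsf T}Q_*v\ge\frac67\|v\|^2$ for $v\in\mathcal K$.

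Compare powers of $\sqrt\rho$ in Lemma 6.2. On the block with given $|I|$ and $|J|$, the matrix $\Lambda$ is the sum of $\mathcal L_aQ_b\mathcal L_{a'}^{\mathsf T}$ over $a+b+a'\le D_V-(|I|+|J|)/2$. Thus each block of $\mathcal E=\mathcal L_*Q_*\mathcal L_*^{\mathsf T}-\Lambda$ involves only terms with $a+b+a'>D_V-r$. Using (1) and $\zeta^{D_V-r}\le\beta^{9r/2}$, we get
$$\|\mathcal L_*^{-1}\mathcal E\mathcal L_*^{-\mathsf T}\|\le4(r+1)^2(2D_V+1)^3\,2^{r^2}\beta^{-2r}\zeta^{D_V-r}\le\beta^{3r/2-1}\le\tfrac14 .$$
Therefore $\Theta=\mathcal L_*^{-1}\Lambda\mathcal L_*^{-\mathsf T}$ is positive on $\mathcal K$.

By Lemma 4.2, the range of $\Lambda$ lies in $\mathcal K$. The matrix $\mathcal L_*$ preserves $\mathcal K$, and hence so does its inverse. So the symmetric matrix $\Theta$ has range in $\mathcal K$, and it is PSD. It follows that $\Lambda\succeq0$. Lemmas 4.2 and 4.3 give the constraints and the objective value. ∎

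### 6.3 Proof of main lemmas

**Lemma 6.5 (Intersection tradeoff).** A tower of total size $\sigma$ with composition $R$ satisfies $\mathrm{def}(R)\le6(\sigma-s(R))$.

*Proof.* This is clear at height 0. Let $(F,F')$ be attached to a ribbon $T$, let $T'=F\circ T\circ F'^{\mathsf T}$, and put
$$i=s(F)+s(T)+s(F')-s(T')=|F^\circ|+|V_T|+|F'^\circ|-|V_{T'}| .$$
It suffices to show that $\mathrm{def}(T')\le\mathrm{def}(T)+6i$.

Call a vertex *repeated* if it lies in at least two of $F^\circ$, $V_T$, $F'^\circ$. There are at most $i$ repeated vertices, with at most $2i$ occurrences in these sets. In particular $|Z|+|Z'|\le2i$. If an edge of $F$ also occurs in $T$ or $F'$, then each of its endpoints in $F^\circ$ lies in $Z$. The same holds for $F'$. So an edge with no repeated endpoint is not cancelled.

*Boundary.* Attachment gives $|A_F|\le|A_T|+|Z|$ and $|A_{F'}|\le|B_T|+|Z'|$. So $(|A|+|B|)/2$ grows by at most $i$.

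*Paths.* Fix $|B_F|$ disjoint paths across $F$, and similarly for $F'$. Use them to extend $\nu(T)$ disjoint paths across $T$. At most $2i$ of the resulting walks contain a repeated vertex, and the others are disjoint paths in $T'$. So $\nu(T')\ge\nu(T)-2i$.

*Isolated vertices.* Let $v$ be counted by $\mathrm{iso}(T')$ and not repeated. It is not in $F^\circ$ or $F'^\circ$, since it would then have an uncancelled edge. If $v\notin A_T\cup B_T$, then $v$ is counted by $\mathrm{iso}(T)$. If $v\in A_T$, the last edge of the fixed path of $F$ ending at $v$ was cancelled, so its other endpoint is in $Z$. Different $v$ give different vertices of $Z$. The case $v\in B_T$ is symmetric. Hence $\mathrm{iso}(T')\le\mathrm{iso}(T)+i+2i$.

Adding the three estimates proves the claim. ∎

We next sum over many ribbons at once. A *chain* is a composable sequence of at most $4r+1$ ribbons, at most one of which has an edge inside its own set $A\cap B$. Towers and single left ribbons are chains. The *core* of a chain is the set of vertices lying in $A\cap B$ for every member.

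**Lemma 6.6 (Summation).** Let $0<\sigma\le D_V$. Assign a real coefficient $u$ to each chain of total size $\sigma$ that has no edge inside its core. Suppose that $u$ is unchanged when a chain is moved by a permutation of $X$ fixing its core pointwise. Suppose also that
$$|u|\,N^{s(R)}\beta^{s(R)-\mathrm{def}(R)}\le\theta,$$
where $R$ is the composition of the chain. Then $\|\sum uM_R\|\le2^{C_0D_V\sigma}\theta$ for an absolute constant $C_0$.

*Proof.* A vertex outside the core lies in $V\setminus(A\cap B)$ for some member, and contributes at least $\frac12$ to that member's size. So there are $m\le2\sigma$ such vertices, and at most $3D_V$ vertices in all. Label the core $C$ in a fixed order of $X$, and label the other vertices arbitrarily. This turns the chain into an abstract *pattern*. Each chain arises from $m!$ pairs of a pattern and an embedding.

We count the patterns, using $\sigma\ge\frac12$ and $r\le D_V$.

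- The choices of $|C|$, $m$, the length, and the exceptional member contribute $2^{O(D_V\sigma)}$.
- The vertex sets and boundaries of the members contribute at most $5^{m(4r+1)}$.
- A member $R_i$ has at most $2s(R_i)\cdot3D_V$ possible edges that are not inside its set $A\cap B$. The exceptional member has at most $3mD_V$ further possible edges.

So there are $2^{O(D_V\sigma)}$ patterns.

Fix a pattern and unit vectors $f,g$. For each $C$, Lemma 5.1 bounds the contribution to $f^{\mathsf T}(\sum uM_R)g$ by $\theta\|f_C\|\|g_C\|$. Here $f_C$ evaluates $f$ on $C$ together with an ordered tuple of at most $m$ further distinct vertices, and $g_C$ is defined similarly. We have $\sum_C\|f_C\|^2\le r^m$ and $\sum_C\|g_C\|^2\le r^m$. By Cauchy–Schwarz, the pattern contributes at most $r^m\theta$. ∎

*Proof of Lemma 6.3.* In a tower with core $C$, only the middle ribbon can have edges inside $C$. Changing these edges gives another tower, because attachment to $T$ depends only on $V_T$, $A_T$ and $B_T$. Summing over these edges gives a factor $\mathrm{cl}(C)$. We may therefore apply Lemma 6.6 with
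$$u=(-1)^j\rho^b\,\mathrm{cl}(C)\,\big(\Gamma[A_R,A_R]\,\Gamma[B_R,B_R]\big)^{-1/2}$$
on towers, and $u=0$ on other chains. Note that $|u|\le\rho^b$. By Lemma 6.5 and $\rho\beta^{-6}\le k\beta^4$,
$$\rho^bN^{s(R)}\beta^{s(R)-\mathrm{def}(R)}\le(k\beta)^{s(R)}(\rho\beta^{-6})^{b-s(R)}\le(k\beta)^b .$$
Now (1) gives the bound $\zeta^b$. ∎

*Proof of Lemma 6.4.* Apply Lemma 6.6 to left ribbons, with $u=\rho^a\beta^{(|A_L|-|B_L|)/2}=\rho^a\beta^{\mathrm{def}(L)}$ and $\theta=(k\beta)^a$. This gives the norm bound.

Next, suppose that $J$ is a clique and $I$ is not. Choose a non-edge $e$ of $G$ inside $I$; it is not inside $J$. Toggling $e$ does not change $\partial$, so it pairs off the left ribbons with $A_L=I$ and $B_L=J$. Hence $\mathcal L_a[I,J]=0$. ∎

## 7 Paley graphs and codes

### 7.1 Paley graphs

*Proof of Theorem 1.4.* In $G_p$, the entry $\chi_{xy}$ is the Legendre symbol of $x-y$. For nonempty $Y\subseteq\mathbb F_p$, Weil's bound [LN97, Theorem 5.41] gives
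$$\Big|\sum_x\prod_{y\in Y}\chi_{xy}\Big|\le(|Y|-1)\sqrt p .$$
So $G_p$ is $\gamma$-unbiased with $\gamma=(\log p)/\sqrt p$, and Theorem 1.8 applies. ∎

### 7.2 Codes

Fix $\eta\in(0,\frac15)$. Take $\varepsilon$ small in terms of $\eta$, and then $n$ large. Put $t=\lfloor(1-\eta)\varepsilon^2n\rfloor$ and $\gamma=\varepsilon^{(1-2\eta)t}$. For words $x,y$, write $\xi(x)=\sum_ix_i$, and let $xy$ be the coordinatewise product. The following lemma is proved in Appendix A.

**Lemma 7.1.** There are $a=a(\eta)\in(0,\frac14]$ and symmetric functions $h,h_0$ on $\{\pm1\}^n$ such that:

1. $|h|\le1$ everywhere, $h=-1$ where $|\xi|>2\varepsilon n$, and $|h|\le e^{-a\varepsilon^2n}$ where $|\xi|\le\varepsilon n$.
2. $\|h-h_0\|_\infty\le\varepsilon^{2t}$.
3. $\widehat h_0(S)=0$ for $|S|<t$, and $|\widehat h_0(S)|\le\varepsilon^{(1-\eta/4)|S|}$ for all $S$.

Call a set of words *spread* if $|\langle y,y'\rangle|\le\varepsilon^{1-\eta/4}n$ for any two of its members.

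**Lemma 7.2.** Every spread set $\{y_1,\dots,y_q\}$ with $q\ge1$ satisfies $|\mathbb E_x\prod_ih(xy_i)|\le\gamma/2$.

*Proof.* Let $q_0=\lceil a^{-1}\ln(1/\varepsilon)\rceil$.

*Case $q\ge q_0$.* For $J\subseteq[q_0]$ and any signs, $\|\sum_{i\in J}\pm y_i\|^2\le2|J|n$. By Hoeffding's inequality, the probability that $|\langle x,y_i\rangle|>\varepsilon n$ for all $i\in J$ is at most $2^{|J|}e^{-|J|\varepsilon^2n/4}$. Keeping only the first $q_0$ factors, property 1 gives
$$\mathbb E_x\prod_i|h(xy_i)|\le3^{q_0}e^{-aq_0\varepsilon^2n}\le3^{q_0}\varepsilon^{\varepsilon^2n}\le\gamma/2 .$$

*Case $q<q_0$.* Replacing $h$ by $h_0$ changes the mean by at most $q2^q\varepsilon^{2t}\le\gamma/4$. For $q=1$ the new mean is zero, so let $q\ge2$. Write $h_0=\sum_{j\ge t}c_jK_j$, where $K_j(x)=\sum_{|S|=j}\prod_{l\in S}x_l$. The mean of $\prod_iK_{j_i}(xy_i)$ is the coefficient of $\prod_iz_i^{j_i}$ in
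$$\Psi(z)=\prod_{l=1}^n(1+v_l),\qquad v_l=\sum_{\substack{\emptyset\ne J\subseteq[q]\\|J|\text{ even}}}\ \prod_{i\in J}z_iy_{il}.$$
Take all $|z_i|$ equal to $z_0=\varepsilon^{1/2+\eta/4}$, so that $qz_0\le\varepsilon^{1/2+\eta/8}$. Use $|1+v|\le\exp(\mathrm{Re}\,v+|v|^2/2)$, and bound the terms with $|J|=2$ by spreadness. This gives
$$\ln|\Psi|\le n\big((qz_0)^2\varepsilon^{1-\eta/4}+2(qz_0)^4\big)\le3\varepsilon^2n .$$
By Cauchy's coefficient estimate and property 3,
$$\Big|\mathbb E_x\prod_ih_0(xy_i)\Big|\le e^{3\varepsilon^2n}\Big(\sum_{j\ge t}\varepsilon^{(1-\eta)j/2}\Big)^q\le4e^{3\varepsilon^2n}\varepsilon^{(1-\eta)t}\le\gamma/4 .\qquad∎$$

*Proof of Theorem 1.5.* Sample $N=\lceil\gamma^{-3}\rceil$ independent uniform words. Join each pair $x,y$ independently with probability $(1+h(xy))/2$.

A given pair violates spreadness with probability at most $2\exp(-\varepsilon^{2-\eta/2}n/2)=o(N^{-2})$. So with high probability the sample is spread, and in particular its words are distinct. By property 1, the graph is then a subgraph of $H_{n,\varepsilon}$.

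Fix a nonempty set $Y$ of at most $\log(1/\gamma)$ sample indices. Condition on their words, and assume that these are spread. The signs $\prod_{y\in Y}\chi_{xy}$, for $x\notin Y$, are independent. By Lemma 7.2 their means have absolute value at most $\gamma/2$. So their sum exceeds $\gamma N$ in absolute value with probability at most $2e^{-\gamma^2N/8}$.

There are only $2^{O(\log^2(1/\gamma))}$ sets $Y$, so the graph is $\gamma$-unbiased with high probability. Theorem 1.8 gives value at least $\gamma^{-1/5+\eta}$ up to degree $c\log(1/\gamma)$. Since $\log(1/\gamma)\ge(1-3\eta)\varepsilon^2\log(1/\varepsilon)\,n$ and $\eta$ is arbitrary, the theorem follows. ∎

## 8 Open Problems

The main question for Paley graphs is whether some constant degree gives $p^{1/2-\Omega(1)}$. Lemma 5.1 uses only one-variable character sums. Estimates in several variables may raise the exponent $\frac1{10}$.

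For codes, the constant in front of $\varepsilon^2\log\frac1\varepsilon$ remains undetermined. It is also open whether this order persists at degree $2^{\Omega(n)}$. Our auxiliary graph has density about $\frac12$, so that extension would call for a sparse version of Theorem 1.8.

## Appendix A: Construction of the kernel

We prove Lemma 7.1. Norms $\|\cdot\|_2$ refer to the uniform measure on the cube. Put $\kappa=\eta^2/64$ and $s_1=2(1-\kappa)\varepsilon n$.

**A smooth window.** We amplify a rough approximation by a binomial tail, as in [DGJSV10]. Let $\psi$ be the convolution of the indicator of $[-s_1-\kappa\varepsilon n,\,s_1+\kappa\varepsilon n]$ with the Fejér density
$$\frac{1-\cos\theta u}{\pi\theta u^2},\qquad \theta=\frac{13}{\kappa\varepsilon n}.$$
This density has mass less than $0.1$ on $|u|>\kappa\varepsilon n$. So $\psi(s)\ge0.9$ for $|s|\le s_1$, and $\psi(s)\le0.1$ for $|s|\ge2\varepsilon n$.

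Let $m=\lceil16t\ln(1/\varepsilon)\rceil$ and $w(s)=\Pr[\mathrm{Bin}(m,\psi(s))>m/2]$. Then $0\le w\le1$. By Hoeffding's inequality, $w\ge1-\varepsilon^{5t}$ for $|s|\le s_1$, and $w\le\varepsilon^{5t}$ for $|s|\ge2\varepsilon n$.

The function $w$ is entire of exponential type at most $m\theta\le b\varepsilon$, where $b=(210/\kappa)\ln(1/\varepsilon)$. Bernstein's inequality therefore gives $|w^{(j)}|\le(b\varepsilon)^j$ on the real line. Regard $w$ as the function $w(\xi(x))$ on the cube. Its Fourier coefficient at $S$ is an average of $|S|$-fold difference quotients, so
$$|\widehat w(S)|\le(b\varepsilon)^{|S|}. \tag{5}$$

**Removing the low degrees.** Let $\Pi$ be the orthogonal projection onto symmetric functions of degree less than $t$. The orthonormal Krawtchouk polynomials satisfy
$$\xi k_j=\sqrt{(j+1)(n-j)}\,k_{j+1}+\sqrt{j(n-j+1)}\,k_{j-1}.$$
So every $f$ in the range of $\Pi$ has $\|\xi^jf\|_2\le(2\sqrt{(t+j)n})^j\|f\|_2$. For $j=\lfloor\eta\varepsilon^2n/2\rfloor$ the base is at most $s_1e^{-\eta/8}$. Hence
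$$\|f\,\mathbf 1[|\xi|>s_1]\|_2\le2e^{-4\kappa\varepsilon^2n}\|f\|_2 . \tag{6}$$

It follows that $f\mapsto\Pi((1-w)f)$ has norm at most $\frac12$ on the range of $\Pi$. Let $P$ be the solution in this range of
$$P-\Pi((1-w)P)=\Pi(1-w).$$
Define $h_0=w(1+P)-1$. Then $\Pi h_0=0$, so $\widehat h_0(S)=0$ for $|S|<t$. Let $h=h_0$ where $|\xi|\le2\varepsilon n$, and $h=-1$ elsewhere.

**Property 1.** By (6) and $\Pr[|\xi|>s_1]\le2e^{-2(1-2\kappa)\varepsilon^2n}$,
$$\|P\|_2\le2\|\Pi(1-w)\|_2\le8e^{-(1+2\kappa)\varepsilon^2n}.$$
For small $\varepsilon$, each attained value of $\xi$ in $[-2\varepsilon n,2\varepsilon n]$ has probability at least $e^{-2(1+\kappa)\varepsilon^2n}/(n+1)$. Since $P$ is symmetric, $|P|\le\frac12e^{-\kappa\varepsilon^2n/2}$ on this range. This gives property 1 with $a=\kappa/2$.

**Properties 2 and 3.** By symmetry, the coefficient of $1+P$ at $S$ has absolute value at most $2\binom n{|S|}^{-1/2}\le2\varepsilon^{|S|}$ when $|S|<t$, and it is zero otherwise. So for every $B\ge1$ and every $S$,
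$$|\widehat{(1+P)}(S)|\le2B^t(\varepsilon/B)^{|S|}. \tag{7}$$

Taking $B=1/\varepsilon$ gives $\|1+P\|_\infty\le2\varepsilon^{-t}(1+\varepsilon^2)^n\le\varepsilon^{-2t}$. Thus $\|h-h_0\|_\infty\le\varepsilon^{5t}\varepsilon^{-2t}$, which implies property 2.

Finally, take $B=b$ and convolve (7) with (5). For $|S|\ge t$,
$$|\widehat h_0(S)|\le2b^t\,(b\varepsilon+\varepsilon/b)^{|S|}(1+\varepsilon^2)^n\le(30b^2\varepsilon)^{|S|}\le\varepsilon^{(1-\eta/4)|S|},$$
where we used $\varepsilon^2n\le2t$ and the smallness of $\varepsilon$. This is property 3. ∎
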